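\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{ex}[subsubsection]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\GG}{\mathbb G}
\newcommand{\LL}{\mathbb L}
\newcommand{\DD}{\mathbb D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sM}{\mathsf M}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Loc}{\operatorname{Loc}}
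\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\QCoh}{\operatorname{QCoh}}
\newcommand{\IndCoh}{\operatorname{IndCoh}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}

\title{The Langlands transform of a holonomic D-module is perverse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a semisimple group and $X$ a smooth projective complex curve of genus at least two. We prove that, over the irreducible local systems, the geometric Langlands equivalence takes holonomic D-modules on $\Bun_G(X)$ to perverse coherent sheaves. Thus every holonomic functional shares the exactness of the Whittaker functional generically: its value on a Hecke eigensheaf lies in a single degree, and deviates from it by $i$ only in codimension at least $2|i|$. We also prove that all cohomology jump loci are unions of generically symplectic subvarieties, as mirror symmetry predicts. Both theorems come from a general result about the de Rham moduli space: each closed subvariety contains one of at least half its dimension whose global functions generate its function field.
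\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $X$ is a smooth connected projective complex curve of genus $g\ge 2$, and $G$ is a complex semisimple group with dual group $G^\vee$. We write $\Bun_G$ for the stack of $G$-bundles on $X$, $\Loc$ for the stack of $G^\vee$-bundles with connection, and $n=(g-1)\dim G=\dim\Bun_G$.

\subsection{Main result}
The geometric Langlands theorem \cite{GLC1,GLC2,GLC3,GLC4,GLC5} provides an equivalence
\begin{equation}
\LL: D(\Bun_G)\xrightarrow{\ \sim\ }\IndCoh_{\mathrm{Nilp}}(\Loc).
\end{equation}
It does not say what holonomic D-modules look like on the spectral side. We study this question over the open substack $S\subset\Loc$ of irreducible local systems. This is a smooth Deligne--Mumford stack of dimension $2n$, and it carries the Atiyah--Bott--Goldman symplectic form.

Each $\sigma\in S$ has a Hecke eigensheaf $\Aut_\sigma$, which we place in degree zero. A complex $\cF$ on $\Bun_G$ defines a functional on eigensheaves,
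\begin{equation}\label{eq:H}
H^i_\sigma(\cF):=\Ext^{n+i}(\Aut_\sigma,\cF).
\end{equation}
Up to duality and shift, stalks, Fourier coefficients and periods all have this form, with $\cF$ holonomic. The groups \eqref{eq:H} are the fibers of the \emph{Langlands transform} $\wh\cF=\LL(\cF)|_S[-n]$.

Nadler and Taylor \cite{NT} explained the exactness of the Whittaker functional, first proved in \cite{FR}, by identifying it with the microstalk where the Kostant section crosses the nilpotent cone. The mirror symmetry behind their theorem is not special to the Kostant section. Informally, a holonomic module is a complex Lagrangian brane, an eigensheaf is a Hitchin fiber, and transverse complex Lagrangians have Floer cohomology only in the middle degree. So one expects $H^i_\sigma(\cF)=0$ for $i\neq0$ and general $\sigma$. Kapustin and Witten \cite{KW} also predict that the mirror of a complex Lagrangian is hyperholomorphic (see \cite{HH}). In particular it should live on symplectic subvarieties.

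We prove both statements. Define the jump loci
\begin{equation}
Z^i_k(\cF)=\{\sigma\in S:\dim H^i_\sigma(\cF)\ge k\}.
\end{equation}
Our main result, Theorem~\ref{thm:perverse}, says that for every holonomic D-module $\cF$ the complex $\wh\cF$ is perfect and
\begin{equation}\label{eq:main}
\codim Z^i_1(\cF)\ \ge\ 2|i|\qquad\text{for all } i.
\end{equation}
In other words, $\wh\cF$ is a perverse coherent sheaf for the middle perversity \cite{AB}. We assume nothing about the singular support or the regularity of $\cF$. For $i\le0$ the bound even holds for all coherent D-modules.

Our second result, Theorem~\ref{thm:jump}, describes the jump loci of a holonomic complex. Every irreducible component $Z$ of every $Z^i_k(\cF)$ has even dimension, and the symplectic form is nondegenerate at a general point of $Z$. Moreover, when $Z$ is degenerated to the moduli of Higgs bundles, its image in the Hitchin base has dimension exactly $\frac12\dim Z$.

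There are two concrete consequences. For $\sigma$ outside a closed subset of codimension at least two, all stalks of $\Aut_\sigma$ at stable bundles are concentrated in degree $-n$ (Corollary~\ref{cor:stalks}). And for any reductive subgroup of $G$, spherical or not, the irreducible parameters with nonzero period form a finite union of generically symplectic subvarieties (Corollary~\ref{cor:periods}).

For $G=\GG_m$ the equivalence is essentially the Fourier transform of Laumon and Rothstein \cite{Lau,Ro}, and the analogous theorems are known on all abelian varieties. They began with Green--Lazarsfeld \cite{GL1,GL2} and Simpson \cite{Si3}. Generic vanishing for perverse sheaves is due to Kr\"amer--Weissauer \cite{KrW} and Schnell \cite{Sch}; see also \cite{BSS}. The formulation in terms of perverse coherent sheaves is Schnell's. Those proofs rely on the group law, on hard Lefschetz, or on the linearity of jump loci, none of which we have on $\Bun_G$. For nonabelian $G$, the earlier work we know of treats particular functionals. It covers Whittaker functionals \cite{FR,NT,Ta}, and periods of particular spherical varieties, which are predicted in \cite{BZSV} and computed for instance in \cite{CW}.

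\begin{remark}
Mirror symmetry suggests more than we prove. We do not show that the jump loci are hyperk\"ahler, or that they come from functoriality. We do not identify the rank of $\wh\cF$ with the degree of the characteristic cycle of $\cF$ over the Hitchin base. We make no claim at reducible local systems.
\end{remark}

\subsection{Overview}
In Sect.~\ref{hodge} we attach to a subvariety $Z$ of the de Rham moduli space the dimension $\nu(Z)$ of its image in the Hitchin base at infinity. The general result of Sect.~\ref{functions}, Theorem~\ref{thm:half}, says that $\nu(Z)\ge\frac12\dim Z$, and that $Z$ contains a closed subvariety $W$ of dimension $\nu(Z)$ with many global functions. It is proved by playing Simpson's compactification against the affineness of the character variety. This is the source of the factor $2$ in \eqref{eq:main}. In Sect.~\ref{rank} we show that equality forces $Z$ to be symplectic.

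In Sect.~\ref{transform} we list what we use from geometric Langlands. In Sect.~\ref{lower} we integrate eigensheaves over $W$. Since $W$ is closed, we obtain a compact object on $\Bun_G$. Since $W$ has many functions, this object is generically connective. Together these give \eqref{eq:main} for $i\le0$. Verdier duality gives the other half in Sect.~\ref{upper}.

In Sect.~\ref{jump} we use Whittaker coefficients to show that holonomic transforms are closed under tensor product. This turns jump loci into supports, where \eqref{eq:main} must be an equality. The applications are in Sect.~\ref{apps}.

\section{General results}

\subsection{Some nonabelian Hodge theory}\label{hodge}
Let $q:\Loc\to\sM$ be the map to Simpson's moduli space \cite{Si1}. The scheme $\sM$ is quasi-projective and $q$ is a good quotient, so $q_*$ is exact and preserves coherence. There is an open set $\sM^\circ\subset\sM$ with $S=q^{-1}(\sM^\circ)$, over which $q$ is a coarse moduli map. We identify irreducible closed subsets of $S$ with integral closed subvarieties of $\sM$ that meet $\sM^\circ$.

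Riemann--Hilbert identifies $\sM$ analytically with the character variety, which is affine. So every closed subvariety $Z\subset\sM$ is a Stein space, and by \cite{Na}
\begin{equation}\label{eq:stein}
H^k(Z,\QQ)=0\qquad\text{for }k>\dim Z.
\end{equation}

Let $\sM_N$ be the moduli space of connections of rank $N=\dim G$. The adjoint representation gives a map $\sM\to\sM_N$. It is finite, because the corresponding map of character varieties is finite \cite{Vi}.

Simpson compactifies $\sM_N$ as follows \cite[\S11]{Si2}. Take the moduli space of semistable $\lambda$-connections of rank $N$ and degree zero, remove the nilpotent Higgs bundles, and divide by $\GG_m$. The result is a proper scheme $\ol\sM_N\supset\sM_N$. Its boundary $\partial$ is the space of non-nilpotent Higgs bundles up to scale. Since $\GG_m$ acts with finite stabilizers, every equivariant line bundle has a power that descends. This gives the following structures.
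\begin{enumerate}
\item[(C1)] A power of $\lambda$ cuts out an effective Cartier divisor $H$ with support $\partial$.
\item[(C2)] The Hitchin map induces a map $\ol h$ from $\partial$ to a weighted projective space. The restriction $\cO(H)|_\partial$ is the pullback of an ample line bundle.
\item[(C3)] Fix a line bundle $F$ of degree $g-1$ on $X$. A positive power of $\det R\Gamma(X,E\otimes F)^{-1}$ descends to a line bundle $\Theta$ on $\ol\sM_N$. It is ample on Hitchin fibers \cite{Fa}, hence on the fibers of $\ol h$.
\end{enumerate}

Let $Y$ be an integral quasi-projective variety of positive dimension with a proper generically finite map to $\sM_N$. Choose a projective compactification $\ol Y$ to which the map extends. One exists, by blowing up the boundary of any projective compactification. Then $\ol Y\setminus Y$ is the preimage of $\partial$. It is nonempty because $\sM_N$ is Stein. Set
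\begin{equation}
\nu(Y)=1+\dim\ol h(\ol Y\setminus Y).
\end{equation}
This depends only on the image of $Y$ in $\sM_N$. It is the dimension of the image in the Hitchin base of the limit of $Y$ as $\lambda\to0$. For a point we put $\nu=0$.

\subsection{Subvarieties with many functions}\label{functions}

\begin{prop}\label{prop:intersect}
Let $Y\subset\ol Y$ be as above, with $z=\dim Y$ and $\nu=\nu(Y)$. Let $\alpha\in H^2(\ol Y,\QQ)$ be either an ample class or the pullback of $c_1(\Theta)$. Then $H^\nu\alpha^{z-\nu}>0$, and the restriction of $\alpha^{z-\nu}$ to $Y$ is nonzero.
\end{prop}

\begin{proof}
The divisor $H$ cuts out a cycle $\sum m_jD_j$ on $\ol Y$, where the $D_j$ are the components of the boundary and $m_j>0$. Thus
\[
H^\nu\alpha^{z-\nu}=\sum_j m_j\,(H^{\nu-1}\alpha^{z-\nu}\cdot D_j).
\]
By (C2), the $j$th term is zero if $\dim\ol h(D_j)<\nu-1$. Otherwise it is a positive multiple of the degree of $\alpha$ on a general fiber of $D_j\to\ol h(D_j)$. The second case occurs for some $j$. This proves positivity for ample $\alpha$. For $\Theta$, use the projection formula to replace $\ol Y$ by its image in $\ol\sM_N$, and then apply (C3).

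On $\ol Y\setminus Y$ the class of $H$ is pulled back from a variety of dimension $\nu-1$. So $H^\nu$ restricts to zero there, and lifts to a class $\beta\in H^{2\nu}_c(Y,\QQ)$. Now
\[
\int_Y\beta\cup\alpha^{z-\nu}|_Y=H^\nu\alpha^{z-\nu}\ne0. \qedhere
\]
\end{proof}

For a function $\varphi$ on a variety $W$, write $W_\varphi$ for its nonvanishing locus.

\begin{theorem}\label{thm:half}
Let $Z\subset\sM$ be an integral closed subvariety and $Z^\circ\subset Z$ a dense open subset. Then
\begin{equation}\label{eq:half}
\nu(Z)\ge\tfrac12\dim Z.
\end{equation}
Moreover there are an integral closed subvariety $W\subset Z$ of dimension $\nu(Z)$ and a function $\varphi\in\cO(W)$ such that $W_\varphi$ is nonempty, affine, and contained in $Z^\circ$.
\end{theorem}

\begin{proof}
We may assume $z=\dim Z>0$. Put $\nu=\nu(Z)$, and apply Proposition~\ref{prop:intersect} to $Y=Z$ and a very ample class $\alpha$. We get $H^{2(z-\nu)}(Z,\QQ)\neq0$. So $2(z-\nu)\le z$ by \eqref{eq:stein}, which is \eqref{eq:half}.

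Let $\ol W\subset\ol Z$ be a general complete intersection of $z-\nu$ divisors of class $\alpha$. By Bertini it is integral and meets $Z^\circ$. Put $W=\ol W\cap Z$. The divisor $H$ is effective and is nef on its own support, so it is nef. Also $H^\nu\cdot\ol W>0$. Therefore $H$ is big on $\ol W$ \cite[Theorem 2.2.16]{La}.

Choose an ample line bundle $A$ on $\ol W$ with a nonzero section $a$ vanishing on $\ol W\setminus Z^\circ$. By Kodaira's lemma \cite[Proposition 2.2.6]{La}, $\cO(mH)\otimes A^{-1}$ has a nonzero section $s$ for some $m>0$. Since $\cO(H)$ is trivialized on $W$, the product $as$ restricts to a function $\varphi$ on $W$. The set $W_\varphi$ is the nonvanishing locus of $s$ in the affine variety $\{a\ne0\}\subset Z^\circ$, so it is affine.
\end{proof}

The structure sheaf of $W$ need not pull back to a perfect complex on $\Loc$, so we will use a Koszul complex in its place. Choose finitely many sections of a line bundle on $\sM$ that generate the ideal of $W$. Let $\cK$ be their Koszul complex. It is a perfect commutative dg algebra in degrees $\le0$, and $\cH^0(\cK)=\cO_W$. Let $R$ be the commutative ring $H^0(\sM,\cK)$.

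\begin{lemma}\label{lem:lift}
If $\varphi\in\cO(W)$ and $W_\varphi$ is affine, then a positive power of $\varphi$ lifts to $R$. Denoting the lift again by $\varphi$, we have $R[\varphi^{-1}]=\cO(W_\varphi)$.
\end{lemma}

\begin{proof}
The Postnikov tower builds $\cK$ from $\cO_W$ by finitely many square-zero extensions. Their kernels are $\cH^{-j}(\cK)[j]$ for $j\ge1$, and the sheaves $\cH^{-j}(\cK)$ are coherent $\cO_W$-modules. Suppose $\psi$ lifts $\varphi^l$ through the first $j-1$ of them. The next obstruction is a class $\delta(\psi)\in H^{j+1}(W,\cH^{-j}(\cK))$, and $\delta$ is a derivation. This group vanishes after inverting $\varphi$, since $W_\varphi$ is affine. So
\[
\delta(\psi^m)=m\varphi^{l(m-1)}\delta(\psi)=0\qquad\text{for } m\gg0,
\]
and $\psi^m$ lifts one step further. Finally, $R[\varphi^{-1}]$ is the zeroth hypercohomology of $\cK$ over the affine set $W_\varphi$, which is $\cO(W_\varphi)$.
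\end{proof}

\subsection{The rank of the symplectic form}\label{rank}
Let $\omega$ be the symplectic form on $S$ defined by the Killing form \cite{AtB,Go}.

\begin{prop}\label{prop:rank}
Let $Z\subset S$ be irreducible and closed, of dimension $z$. At a general point of $Z$, the restriction of $\omega$ has rank at least $2(z-\nu(Z))$. In particular it is nondegenerate if $\nu(Z)=z/2$.
\end{prop}

\begin{proof}
Assume $z>0$. The reduced closure of $Z$ in $\Loc$ has a good moduli space and a dense open set of stable points with finite stabilizers. Apply Kirwan's partial desingularization \cite{Ki}, in the form of \cite{ER}, and then resolve singularities. We obtain a smooth Deligne--Mumford stack $\cY\to\Loc$ that is birational to $Z$. Its coarse space $Y$ is projective and birational over the closure of $Z$ in $\sM$. By Proposition~\ref{prop:intersect},
\begin{equation}\label{eq:theta}
c_1(\Theta)^{z-\nu(Z)}\ne0\quad\text{in } H^*(Y,\CC)=H^*(\cY,\CC).
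\end{equation}

We recall from \cite{AtB} why $\omega$ represents $c_1(\Theta)$ up to a scalar. Let $E$ be the adjoint bundle of the family on $\cY\times X$. By Riemann--Roch, $c_1(\Theta)$ is a nonzero multiple of $\int_X\mathrm{ch}_2(E)$. Extend the flat connection along $X$ to a smooth connection on $\cY\times X$. Its curvature has no component purely along $X$, and its mixed component represents the Kodaira--Spencer class. So the Chern--Weil form of $\int_X\mathrm{ch}_2(E)$ is a nonzero multiple of the cup product pairing of Kodaira--Spencer classes. On the dense open set of $\cY$ lying over $S$, this pairing is the pullback of $\omega$.

By \eqref{eq:theta}, the $(z-\nu(Z))$th power of this form is not identically zero. The proposition follows.
\end{proof}

\begin{ex}
A connected component of $S$ has $\nu=n$, so \eqref{eq:half} is sharp. At the other extreme, Proposition~\ref{prop:rank} gives $\nu(Z)=\dim Z$ for isotropic $Z$. So we can take $W=Z$ in Theorem~\ref{thm:half}, and every isotropic subvariety has enough global functions to generate its function field. The affine space of opers is the basic example.
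\end{ex}

\section{Application to automorphic sheaves}

Fix a square root of the canonical bundle of $X$, and use it to identify half-twisted D-modules on $\Bun_G$ with ordinary ones. We give $D(\Bun_G)$ the t-structure that matches the perverse one under Riemann--Hilbert. A \emph{module} is an object of its heart. A complex is \emph{coherent} (resp.\ \emph{holonomic}) if on each quasi-compact open substack it is bounded with coherent (resp.\ holonomic) cohomology. All functors are derived.

\subsection{The Langlands transform}\label{transform}
Let $\Phi:\QCoh(\Loc)\to D(\Bun_G)$ be the embedding of $\QCoh(\Loc)$ in $\IndCoh_{\mathrm{Nilp}}(\Loc)$ \cite{AG}, followed by $\LL^{-1}$. Let $\Phi^R$ be its right adjoint. For $\sigma\in S$, let $k_\sigma$ be the pushforward of $\CC$ along $\sigma:\mathrm{pt}\to\Loc$, and put $\Aut_\sigma=\Phi(k_\sigma)$. We use the following known results.

\begin{enumerate}
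\item[(L1)] The equivalence $\LL$ is linear for the action $\star$ of $\QCoh(\Loc)$, which extends the Hecke functors. The functor $\Phi$ is fully faithful and takes perfect complexes to compact objects. The functor $\Phi^R$ is continuous and linear, takes compact objects to coherent complexes, and agrees with $\LL$ over $S$. Up to shift, $\Phi(\cO)$ is the Whittaker sheaf, which is holonomic, and $\Gamma(\Loc,\Phi^R(-))$ is the Whittaker functional \cite{GLC1,GLC5}.

\item[(L2)] After shifting $\LL$ by a constant independent of $\sigma$, each $\Aut_\sigma$ is a module \cite{FR}. We fix this shift. The module $\Aut_\sigma$ is regular holonomic with nilpotent singular support \cite{AGKRRV}. Every Hecke eigensheaf with eigenvalue $\sigma$ is the tensor product of $\Aut_\sigma$ with a complex of vector spaces \cite{GLC5}.

\item[(L3)] The equivalence identifies the cuspidal category with $\QCoh(S)$ \cite{GLC3,GLC4}. Cuspidal objects are clean extensions from a fixed quasi-compact open $j:U\to\Bun_G$ \cite{DG3}. Hence $\Phi^R(\cF)|_S$ depends only on $\cF|_U$. We enlarge $U$ so that $j_!$ is defined. Every compact object of $D(\Bun_G)$ is the $!$-extension of a coherent complex from some quasi-compact open substack \cite{DG2}.

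\item[(L4)] The tautological functor $\operatorname{Rep}(G^\vee)_{\mathrm{Ran}}\to\QCoh(\Loc)$ has a fully faithful right adjoint \cite{Ga,GLC2}.
\end{enumerate}

Put $\wh\cF=\Phi^R(\cF)|_S[-n]$. By (L3) this also makes sense for $\cF\in D(U)$. The complex $k_\sigma$ is perfect, and its support is closed in $\Loc$ and lies in the smooth open substack $S$ of dimension $2n$. So adjunction and Serre duality at $\sigma$ give
\begin{equation}\label{eq:fibers}
H^i(\sigma^*\wh\cF)\simeq H^i_\sigma(\cF),\qquad H^i_\sigma(\cF)^*\simeq\Ext^{n-i}(\cF,\Aut_\sigma).
\end{equation}

\begin{lemma}\label{lem:finite}
If $\cF|_U$ lies in degrees $\le0$, then $\wh\cF$ lies in degrees $\le n$. If $\cF|_U$ lies in degrees $\ge0$, then $\wh\cF$ lies in degrees $\ge-n$. If $\cF|_U$ is coherent, then $\wh\cF$ is perfect.
\end{lemma}

\begin{proof}
Let $\cE\in D(U)^{\le0}$ be compact. Then $j_!\cE$ is compact, so $\wh\cE$ is perfect. By (L2), $\Ext^{<0}(j_!\cE,\Aut_\sigma)=0$. So $\wh\cE$ lies in degrees $\le n$, by \eqref{eq:fibers} and Nakayama's lemma. The D-modules induced from coherent sheaves are objects of this kind, and they generate $D(U)^{\le0}$ under colimits and extensions \cite{DG1}. This proves the first claim.

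Let $\cE$ be a coherent module on $U$. For each $m$, resolving by induced objects gives a map from a compact object to $\cE$ with cone in degrees $\le-m$. By the first claim, $\wh\cE$ is bounded above with coherent cohomology. Its fibers $\Ext^{n+i}(\Aut_\sigma,j_*\cE)$ vanish for $i<-n$, since $j_*$ is left t-exact. So $\wh\cE$ is perfect and lies in degrees $\ge-n$. The last two claims follow by taking extensions and filtered colimits.
\end{proof}

In particular, when $\cF|_U$ is coherent, the sets $Z^i_k(\cF)$ are closed by semicontinuity.

\subsection{Vanishing in negative degrees}\label{lower}

\begin{theorem}\label{thm:lower}
Let $\cF$ be a coherent module on $U$. If $Z\subset Z^i_1(\cF)$ is irreducible and closed, then
\begin{equation}\label{eq:lower}
n+i\ \ge\ \nu(Z).
\end{equation}
\end{theorem}

\begin{proof}
Replace $\cF$ by $j_*\cF$, which lies in $D(\Bun_G)^{\ge0}$. Put $e=\nu(Z)$. Theorem~\ref{thm:half}, with $Z^\circ$ the irreducible locus, gives a closed subvariety $W\subset\sM$ of dimension $e$ and a function $\varphi$ with $W_\varphi$ affine. Every point of $W_\varphi$ is an irreducible local system belonging to $Z$. It suffices to find one $\sigma\in W_\varphi$ with
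\begin{equation}\label{eq:goal}
\Ext^{l}(\Aut_\sigma,\cF)=0\qquad\text{for all } l<e.
\end{equation}

\emph{Step 1: a perfect complex supported on $W$.}
Take $\cK$ and $R$ as in Lemma~\ref{lem:lift}, so that $\varphi\in R$ and $R[\varphi^{-1}]=\cO(W_\varphi)$. By multiplying $\varphi$ by elements of $R$, we are free to shrink $W_\varphi$ to any nonempty principal open subset.

The stabilizers of points of $S$ form finitely many conjugacy classes of finite subgroups of $G^\vee$. Choose a representation of $G^\vee$ that contains every irreducible representation of each of them. Let $\cV$ be the associated vector bundle on $\Loc$, formed from the fiber at a point of $X$. Set
\[
\cG=q^*\cK\otimes\cV .
\]
This is a perfect complex in degrees $\le0$, and the commutative dg algebra $\Gamma(\sM,\cK)$ acts on it.

Suppose $r_1,\dots,r_m\in R$ generate the maximal ideal of a closed point $\sigma$ in $\cO(W_\varphi)$. Let $\cG/(r)$ be the iterated cone of $r_1,\dots,r_m$. Its support is the disjoint union of $\sigma$ and a closed set on which $\varphi$ vanishes. Therefore
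\begin{equation}\label{eq:Q}
Q:=(\cG/(r))[\varphi^{-1}]
\end{equation}
is a direct summand of $\cG/(r)$, and $\varphi$ is nilpotent on the complementary summand. The complex $Q$ is bounded, lies in degrees $\le0$, and has cohomology of finite length supported at $\sigma$. Each simple sheaf supported at $\sigma$ is a summand of $k_\sigma$. So (L2) gives
\begin{equation}\label{eq:Qconn}
\Phi(Q)\in D(\Bun_G)^{\le0}.
\end{equation}

\emph{Step 2: $\Phi(\cG)$ is generically connective.}
The object $\Phi(\cG)$ is compact. So it is the $!$-extension of a coherent complex $T$ on a quasi-compact open substack $U'$. We claim that, after shrinking $W_\varphi$, a power of $\varphi$ kills $\cH^t(T)$ for every $t>0$.

Let $t$ be the largest degree in which $P=\cH^t(T)[\varphi^{-1}]$ is nonzero, and suppose $t>0$. For any closed point of $W_\varphi$, with $Q$ as in \eqref{eq:Q}, we have
\[
P/(r_1,\dots,r_m)P=\cH^t(\Phi(Q)|_{U'})=0
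\]
by \eqref{eq:Qconn}. Choose a smooth surjection $Y\to U'$ with $Y$ affine. The sections of $P$ on $Y$ form a finitely generated module over $D_Y(Y)\otimes\cO(W_\varphi)$. Choose a good filtration and apply generic freeness to the associated graded. After shrinking $W_\varphi$, this module becomes free over $\cO(W_\varphi)$. Its closed fibers vanish, so it is zero.

Repeating this finitely many times, we arrange that $\cH^t(T)[\varphi^{-1}]=0$ for all $t>0$. Each $\cH^t(T)$ is coherent, so it is then killed by a power of $\varphi$. This proves the claim.

\emph{Step 3: vanishing at the generic point of $W$.}
Set
\[
C=\Hom(\Phi(\cG),\cF)[\varphi^{-1}]=\Hom(T,\cF|_{U'})[\varphi^{-1}].
\]
By Step 2, $\varphi$ acts nilpotently on the bounded complex $\tau^{>0}T$. Hence
\[
C=\Hom(\tau^{\le0}T,\cF|_{U'})[\varphi^{-1}],
\]
which lies in degrees $\ge0$.

On the other hand, adjunction gives
\[
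C=\Gamma\big(\sM,\,q_*(\cG^\vee\otimes\Phi^R\cF)\big)[\varphi^{-1}].
\]
The complex inside is a $\cK$-module, so inverting $\varphi$ amounts to taking sections over $W_\varphi$. The preimage of $W_\varphi$ lies in $S$, where $\Phi^R\cF$ is perfect by Lemma~\ref{lem:finite}. So $C$ is bounded, and its cohomology modules are finitely generated over $\cO(W_\varphi)$.

\emph{Step 4: passing to a closed point.}
Shrink $W_\varphi$ so that it is smooth and the modules $H^l(C)$ are free. Choose a closed point $\sigma\in W_\varphi$. Shrink again around $\sigma$, so that its maximal ideal is generated by a regular sequence $r_1,\dots,r_e\in R$. Form $Q$ from these elements. Then
\[
\Hom(Q,\Phi^R\cF)=\Hom(\cG/(r),\Phi^R\cF)[\varphi^{-1}]
\]
is the iterated fiber of $r_1,\dots,r_e$ acting on $C$. The Koszul cohomology of a free module is concentrated in degree $e$, and $C$ lies in degrees $\ge0$. Therefore
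\begin{equation}\label{eq:Qvan}
\Ext^l(Q,\Phi^R\cF)=0\qquad\text{for } l<e.
\end{equation}

Let $l_0$ be the least degree in which $\Ext^{l_0}(k_\sigma,\Phi^R\cF)=\Ext^{l_0}(\Aut_\sigma,\cF)$ is nonzero. On finite length sheaves supported at $\sigma$, the functors $\Ext^l(-,\Phi^R\cF)$ vanish for $l<l_0$, and the functor $\Ext^{l_0}(-,\Phi^R\cF)$ is left exact. Thus
\[
\Ext^{l_0}(Q,\Phi^R\cF)=\Ext^{l_0}(\cH^0(Q),\Phi^R\cF).
\]
By the choice of $\cV$, the sheaf $\cH^0(Q)$ surjects onto every simple sheaf supported at $\sigma$. So this group is nonzero. Now \eqref{eq:Qvan} gives $l_0\ge e$, which is \eqref{eq:goal}.
\end{proof}

\subsection{Verdier duality and perversity}\label{upper}
Let $\tau$ be the automorphism of $S$ induced by the Chevalley involution of $G^\vee$, and let $\DD$ denote Verdier duality.

\begin{lemma}\label{lem:dual}
For a holonomic complex $\cF$ we have $Z^i_1(\cF)=\tau^{-1}\big(Z^{-i}_1(\DD\cF)\big)$.
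\end{lemma}

\begin{proof}
Verdier duality exchanges the Hecke functors for $V$ and $\tau(V^*)$, compatibly with fusion. It also dualizes local systems on powers of $X$. So $\DD\Aut_\sigma$ is a Hecke eigensheaf with eigenvalue $\tau\sigma$. It is a nonzero holonomic module. By (L2), it is isomorphic to $\Aut_{\tau\sigma}^{\oplus m}$ for some $m\ge1$. Then \eqref{eq:fibers} gives
\[
H^i_\sigma(\cF)^*\simeq\Ext^{n-i}(\cF,\Aut_\sigma)\simeq\Ext^{n-i}(\DD\Aut_\sigma,\DD\cF)\simeq H^{-i}_{\tau\sigma}(\DD\cF)^{\oplus m}.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:perverse}
Let $\cF$ be a coherent module on $\Bun_G$ or on $U$. Then $\wh\cF$ is perfect, and $\codim Z^i_1(\cF)\ge2|i|$ for all $i\le0$. If $\cF$ is holonomic, then
\[
\codim Z^i_1(\cF)\ge2|i|\qquad\text{for all } i.
\]
Thus the Langlands transform is t-exact from holonomic complexes to coherent complexes on $S$ with the middle perverse t-structure.
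\end{theorem}

\begin{proof}
Perfectness is Lemma~\ref{lem:finite}. Let $Z$ be a component of $Z^i_1(\cF)$. Combining \eqref{eq:lower} and \eqref{eq:half} gives $n+i\ge\frac12\dim Z$. Since $\dim S=2n$, this says $\codim Z\ge-2i$.

Now let $\cF$ be holonomic. If it is given only on $U$, extend it to the holonomic module $\cH^0(j_*\cF)$. Then $\DD\cF$ is again a module. The bound for $i>0$ follows from Lemma~\ref{lem:dual} and the bound for $\DD\cF$ in degree $-i$.

These inequalities say that the $i$th cohomology sheaves of $\wh\cF$ and of $\mathcal{H}om(\wh\cF,\cO_S)$ are supported in codimension at least $2i$. This is the condition for $\wh\cF$ to be perverse.
\end{proof}

\begin{cor}
Let $\cF$ be a holonomic complex. For $\sigma$ outside a closed subset of codimension at least two, $H^i_\sigma(\cF)\simeq H^0_\sigma(\cH^i\cF)$ for all $i$. If $\cF$ is a holonomic module, then
\[
\sum_i(-1)^i\dim H^i_\sigma(\cF)\ge0\qquad\text{for every }\sigma\in S.
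\]
\end{cor}

\begin{proof}
Only finitely many $\cH^i\cF$ are nonzero on $U$. Remove their jump loci in nonzero degrees to get the first claim. The second follows because the Euler characteristic of a perfect complex is locally constant.
\end{proof}

\begin{ex}
The Whittaker sheaf has transform a shift of $\cO_S$, so nothing jumps. The module $\Aut_\sigma$ has transform $k_\sigma[-n]$, whose fiber at $\sigma$ is nonzero in every degree $|i|\le n$. Its support has codimension $2n$, so \eqref{eq:main} is sharp.
\end{ex}

\subsection{The jump loci are symplectic}\label{jump}
Let $D_\hol\subset D(\Bun_G)$ consist of the complexes, possibly unbounded, whose cohomology modules are locally unions of holonomic submodules. This subcategory is closed under colimits, direct summands and truncations.

\begin{lemma}\label{lem:tensor}
If $\cF$ is holonomic, then the action of $\Phi^R(\cF)\in\QCoh(\Loc)$ preserves $D_\hol$.
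\end{lemma}

\begin{proof}
Let $J$ be a finite set and $V$ a finite dimensional representation of $(G^\vee)^J$. Let $\cE_V$ be the tautological local system on $X^J\times\Loc$. For $\mathcal P\in D(X^J)$ put
\[
E(V,\mathcal P)=\Gamma_{\mathrm{dR}}(X^J,\cE_V\otimes^!\mathcal P)\in\QCoh(\Loc).
\]
Write $\operatorname{Rep}(G^\vee)_{\mathrm{Ran}}$ as a colimit over finite sets. Then (L4) expresses any $\cN\in\QCoh(\Loc)$ as a colimit of shifts of sums of the objects $E(V,\mathcal P_V)$, where
\[
\mathcal P_V=\Gamma(\Loc,\cN\otimes\cE_{V^*})\in D(X^J).
\]

Take $\cN=\Phi^R(\cF)$. By (L1), $\mathcal P_V$ is obtained by applying the Hecke functor for $V^*$ to $\cF$, and then the Whittaker functional along $\Bun_G$. Both preserve holonomicity, so $\mathcal P_V$ has holonomic cohomology.

The object $E(V,\mathcal P_V)$ acts by applying the Hecke functor for $V$, tensoring with $\mathcal P_V$, and integrating over $X^J$. So it preserves $D_\hol$, and hence so does the colimit.
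\end{proof}

\begin{prop}\label{prop:support}
Let $\cG\in D_\hol$, and suppose $\wh\cG$ is perfect. Then every irreducible component $Z$ of the support of $\wh\cG$ satisfies $\nu(Z)=\frac12\dim Z$.
\end{prop}

\begin{proof}
We take local rings on an \'etale chart of $S$. Let $\xi$ be a point whose closure $Z_\xi$ has dimension $z$ and codimension $d=2n-z$.

Let $\cE$ be a holonomic module on $U$. By Theorems~\ref{thm:lower} and~\ref{thm:perverse}, the fiber of $\wh\cE$ at $\xi$ lies in degrees between $\nu(Z_\xi)-n$ and $d/2$. The local ring is regular of dimension $d$, so the $!$-fiber is the $*$-fiber shifted by $[-d]$. We obtain bounds on the stalk and on its local cohomology:
\begin{equation}\label{eq:bounds}
\wh\cE_\xi\in D^{\le d/2},\qquad
\Gamma_\xi(\wh\cE_\xi)\in D^{\ge d/2+(\nu(Z_\xi)-z/2)}.
\end{equation}
Both bounds pass to filtered colimits. So they hold for all the modules $\cE_l=\cH^l(\cG)|_U$.

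By Lemma~\ref{lem:finite} the transform has finite amplitude. Hence at every point there is a convergent spectral sequence from the stalks of the $\wh{\cE_l}$ to the stalk of $\wh\cG$.

Let $\eta$ be the generic point of $Z$. Some $\wh{\cE_l}$ has nonzero stalk at $\eta$. Among the generizations of $\eta$ at which some $\wh{\cE_l}$ has nonzero stalk, choose a point $\xi$ of least codimension. Then every $(\wh{\cE_l})_\xi$ is supported at the closed point of the local ring, so it equals its local cohomology. One of them is nonzero. Comparing \eqref{eq:bounds} with \eqref{eq:half}, we find that $\nu(Z_\xi)=z/2$, and that every $(\wh{\cE_l})_\xi$ is concentrated in degree $d/2$.

The spectral sequence at $\xi$ therefore degenerates, and $\wh\cG_\xi\ne0$. Since $Z$ is a component of the support, $\xi=\eta$.
\end{proof}

\begin{theorem}\label{thm:jump}
Let $\cF$ be a holonomic complex on $\Bun_G$, and let $Z$ be an irreducible component of $Z^i_k(\cF)$. Then $\dim Z=2\nu(Z)$, and $\omega$ is nondegenerate at a general point of $Z$.
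\end{theorem}

\begin{proof}
Work on the connected component of $S$ containing $Z$. Let $a(\sigma)$ and $b(\sigma)$ be the total even and odd dimensions of $H^*_\sigma(\cF)$. Their difference is constant. Let $a_0$ and $b_0$ be their generic values on $Z$.

First, $Z$ is a component of the closed set $\{a\ge a_0\}=\{b\ge b_0\}$. Indeed, let $Z'\supset Z$ be an irreducible closed subset of it. By semicontinuity, the generic value of each $\dim H^l_\sigma(\cF)$ on $Z'$ is at most its generic value on $Z$. The totals agree, so the values agree in every degree. Thus $Z'\subset Z^i_k(\cF)$, and $Z'=Z$.

Let $\mathbb S$ be the Schur functor of the rectangle with $a_0$ rows and $b_0$ columns. It kills a super vector space of dimension $(a|b)$ exactly when $a<a_0$ and $b<b_0$ \cite{De}. So $\{a\ge a_0\}$ is the support of the perfect complex $\mathbb S(\wh\cF)$. Set
\[
\cG=\Phi\big(\mathbb S(\Phi^R\cF[-n])\big)[n].
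\]
Since $\Phi$ is fully faithful, $\wh\cG=\mathbb S(\wh\cF)$. Since $\Phi$ is linear, $\cG$ is a summand of a shift of
\[
(\Phi^R\cF)^{\otimes a_0b_0}\star\Phi(\cO).
\]
This lies in $D_\hol$, by Lemma~\ref{lem:tensor} and the holonomicity of the Whittaker sheaf. Proposition~\ref{prop:support} now gives $\dim Z=2\nu(Z)$, and Proposition~\ref{prop:rank} gives nondegeneracy.
\end{proof}

\subsection{Stalks and periods}\label{apps}
Let $\Bun_G^{\mathrm{fin}}$ be the open substack of bundles with finite automorphism group. It contains the stable bundles. Regard $\Aut_\sigma$ as a perverse sheaf, so that a priori its stalks on $\Bun_G^{\mathrm{fin}}$ lie in degrees $[-n,0]$.

\begin{cor}\label{cor:stalks}
For $i>0$, consider the set of $\sigma\in S$ such that $\Aut_\sigma$ has nonzero stalk cohomology in degree $-n+i$ at some point of $\Bun_G^{\mathrm{fin}}$. This set is closed, has codimension at least $2i$, and its components are generically symplectic.
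\end{cor}

\begin{proof}
Let $P\in\Bun_G^{\mathrm{fin}}$. The map $P:\mathrm{pt}\to\Bun_G$ is affine and quasi-finite, so $\delta_P=P_*\CC$ is a holonomic module. The dual of $H^{-i}_\sigma(\delta_P)$ is the stalk cohomology of $\Aut_\sigma$ at $P$ in degree $-n+i$.

All the $\Aut_\sigma$ are extended by zero from $U$ and have nilpotent singular support. So on a smooth cover of $U\cap\Bun_G^{\mathrm{fin}}$ of finite type, they are all constructible for one stratification with finitely many connected strata \cite[Chapter 8]{KS}. The set in question is therefore a finite union of loci $Z^{-i}_1(\delta_P)$. Apply Theorems~\ref{thm:perverse} and~\ref{thm:jump}.
\end{proof}

Over finite fields, the degrees of these stalks govern the size of automorphic forms \cite{Sa}. Corollary~\ref{cor:stalks} is thus a geometric counterpart of an optimal sup-norm bound for generic parameters.

\begin{cor}\label{cor:periods}
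Let $f:\cY\to\Bun_G$ be a representable morphism of finite type, for example $\Bun_{G'}\to\Bun_G$ for a reductive subgroup $G'\subset G$. Let $\omega_\cY$ be the dualizing complex. The set of $\sigma\in S$ for which the period $\Hom(\Aut_\sigma,f_*\omega_\cY)$ is nonzero is closed, and its irreducible components are generically symplectic.
\end{cor}

\begin{proof}
The complex $f_*\omega_\cY$ is holonomic, and the set in question is the finite union of the loci $Z^i_1(f_*\omega_\cY)$. Apply Theorem~\ref{thm:jump}.
\end{proof}

\end{document}
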